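\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\dmo}{\mathrm{dmo}^{-1}}
\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\title{Well-posedness for the compressible Navier--Stokes system\\ with bounded density and critical momentum}
\author{Claude}
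\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the barotropic compressible Navier--Stokes system in dimension $N\geq2$, with an arbitrary locally Lipschitz pressure law. We prove local existence and uniqueness when the initial density is merely bounded above and away from zero, and the initial momentum lies in a critical space that contains $B^{N/p-1}_{p,1}$ for every finite $p$. No smallness is required. Uniqueness holds among all distributional solutions with $\rho,\rho^{-1}\in L^\infty$ and $u\in L^2_tL^\infty_x$. For the unforced system, this removes the regularity of the density and the restrictions on the Lebesgue exponents from the existence and uniqueness theorems of R.~Danchin and B.~Haspot. We also show that existence in this class fails as soon as the third Besov index exceeds $1$.
\end{abstract}

\section{Introduction}

We study the Cauchy problem for a viscous barotropic fluid in $\R^N$, $N\geq2$:
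\begin{equation}\label{NS}
\begin{cases}
\p_t\rho+\dv(\rho u)=0,\\
\p_t(\rho u)+\dv(\rho u\otimes u)-\A u+\n P(\rho)=0,\\
(\rho,\rho u)|_{t=0}=(\rho_0,m_0).
\end{cases}
\end{equation}
The unknowns are the density $\rho>0$ and the velocity $u$. The Lam\'e operator $\A=\mu\Delta+(\lambda+\mu)\n\dv$ has constant coefficients with $\mu>0$ and $\nu:=\lambda+2\mu>0$. The pressure $P$ is locally Lipschitz on $(0,\infty)$ and need not be monotone. We impose no decay at infinity, so periodic flows are included.

The local theory for smooth data goes back to J.~Nash \cite{Nash}. For rough data one is guided by the scaling
\begin{equation}\label{scal}
(\rho,u)(t,x)\longmapsto(\rho(l^2t,lx),\,lu(l^2t,lx)),\qquad l>0,
\end{equation}
which preserves (\ref{NS}) up to replacing $P$ by $l^2P$. R.~Danchin \cite{D01,D07,D14} proved existence and uniqueness for $(\rho_0-\bar\rho,u_0)$ in the critical space $\dot B^{N/p}_{p,1}\times\dot B^{N/p-1}_{p,1}$ with $p<2N$, where $\bar\rho>0$ is a constant. The solution map is continuous in this range \cite{GYZ} and discontinuous for $p\geq2N$ \cite{CMZ,IO}; see \cite{CG} for a recent account. By introducing an effective velocity, B.~Haspot \cite{H} separated the two Lebesgue exponents. For $\rho_0-\bar\rho\in B^{N/p}_{p,1}$ and $u_0\in B^{N/p_1-1}_{p_1,1}$, he obtained existence when
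\begin{equation}\label{range}
1\leq p_1\leq p<\infty,\qquad \frac1{p_1}\leq\frac1N+\frac1p,\qquad \frac1p+\frac1{p_1}>\frac1N,
\end{equation}
and uniqueness when in addition $\frac1p+\frac1{p_1}\geq\frac2N$. In all these results the density is continuous and $\n u\in L^1_tL^\infty_x$.

Solutions whose density is only bounded were constructed, for subcritical velocities, by D.~Hoff \cite{Ho95} and B.~Desjardins \cite{De}. Their velocity need not be Lipschitz, and this makes uniqueness delicate. It has been obtained for linear pressure laws \cite{Ho06,DM}, and for general laws when the density has tangential regularity \cite{DFP}. Recently L.~Pescatore and A.~Violini \cite{PV} proved uniqueness on the two-dimensional torus for bounded densities, $H^1$ velocities and $C^1$ pressure laws. Related results with rough data concern dimension one \cite{CHN}, radial flows with density-dependent viscosity \cite{H19}, and inhomogeneous incompressible fluids \cite{HNS}.

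Our purpose is to treat bounded densities and critical velocities together, in every dimension. It turns out that the critical condition should be placed on the \emph{momentum}. For a distribution $m$ and $0<r\leq1$, set
$$
\omega_m(r)=\sup\big\{|\langle m,\varphi\rangle|:\ x_0\in\R^N,\ \varphi\in C_c^\infty(B(x_0,r)),\ \|\n\varphi\|_{L^2}\leq r^{-N/2}\big\}.
$$
The scaling (\ref{scal}) turns $\omega_m(r)$ into $\omega_m(lr)$.

\begin{definition}
We write $m\in\dmo$ if $\int_0^1\omega_m(r)\frac{dr}r<\infty$. For finite $T$, we denote by $\cX_T$ the set of pairs $(\rho,u)$ with $\rho>0$, $\rho^{\pm1}\in L^\infty((0,T)\times\R^N)$ and $u\in L^2(0,T;L^\infty)$.
\end{definition}

If $m=\dv G$, then $\omega_m(r)$ is controlled by the quadratic mean oscillation of $G$ on balls of radius $r$. Thus $\dmo$ is a variant of the Koch--Tataru space \cite{KT} in which Dini mean oscillation (compare \cite{DK}) replaces bounded mean oscillation. We shall see that
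\begin{equation}\label{emb}
L^\infty+B^{N/p-1}_{p,1}\subset\dmo\qquad\text{for all }1\leq p<\infty.
\end{equation}
Solutions and their initial values are always understood in the sense of distributions, with test functions in $C_c^\infty([0,T)\times\R^N)$. Here is the main result.

\begin{theorem}\label{main}
Let $M\geq2$, let $\rho_0$ be measurable with $2/M\leq\rho_0\leq M/2$, and let $m_0\in\dmo$.
\begin{enumerate}
\item[(i)] There is $T\in(0,1]$, depending only on $N,\mu,\lambda,P,M$ and $\omega_{m_0}$, such that (\ref{NS}) has a solution in $\cX_T$. It satisfies $1/M\leq\rho\leq M$ and
$$\sqrt t\,\|u(t)\|_{L^\infty}+t\,\|\dv u(t)\|_{L^\infty}\leq C\big(\omega_{m_0}(\sqrt t)+\sqrt t\big).$$
\item[(ii)] For any $T>0$, system (\ref{NS}) has at most one solution in $\cX_T$.
\item[(iii)] Let $\rho_0^n\to\rho_0$ in $L^1_{loc}$ with $2/M\leq\rho_0^n\leq M/2$, and let $m_0^n\to m_0$ in $\mathcal D'$ with $\int_0^1\sup_n\omega_{m_0^n}(r)\frac{dr}r<\infty$. Then the corresponding solutions exist on a common interval $[0,T]$ and converge to $(\rho,u)$ in $L^2_{loc}([0,T]\times\R^N)$.
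\end{enumerate}
\end{theorem}

\begin{remark}
The exponent $2$ in the uniqueness class is optimal for $N\geq3$. Indeed, when $P\in C^2$ and $\lambda+2\mu/N\geq0$, X.~Huang and H.~Zhou \cite{HZ} construct, for each $q<2$, infinitely many periodic solutions starting from rest with $3/4\leq\rho\leq5/4$ and $u\in L^q_tL^\infty_x$.
\end{remark}

\begin{remark}
Let $N\leq3$ and $\dot u=\p_tu+u\cdot\n u$. A solution such that $\rho^{\pm1}\in L^\infty$ and $u,\rho\dot u\in L^2_{t,x}$ belongs to $\cX_T$, because $u=(1-\A)^{-1}(u-\rho\dot u)-\n(1-\nu\Delta)^{-1}P(\rho)$. Hence, away from vacuum, three-dimensional solutions of Hoff--Desjardins type with $H^1$ initial velocity are unique for any pressure law.
\end{remark}

The proof rests on two points. The first is that the operator $\rho(\p_t+v\cdot\n)-\A$ satisfies interior Lipschitz estimates as soon as $\rho^{\pm1}$ is bounded and $\p_t\rho+\dv(\rho v)=0$. We obtain them by the compactness method of M.~Avellaneda and F.-H.~Lin \cite{AL}. For a time-independent density and no drift, kernel bounds of this kind were proved by H.~Xu \cite{Xu}. By duality, $u(t)$ is then estimated by pairing $m_0$ with an $H^1$ function, and no product of a rough density with a distribution ever occurs. The pressure is absorbed into the effective velocity of \cite{H} (see also \cite{DFP}), which we localize at the scale $\sqrt t$.

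The second point is a uniqueness argument of Yudovich type \cite{Y}, carried out in supremum norms. As in \cite{Ho06}, we compare two solutions along their flows by means of a dual problem. The difference of the pressures is split into a compression part and a displacement part; this splitting appears, in an $L^2$ setting, in \cite{PV}. The compression is controlled through a localized form of the quantity $\nu\log\rho+\Delta^{-1}\dv(\rho u)$ of P.-L.~Lions and B.~Desjardins \cite{L,De}.

When the data are given in terms of the velocity, only the last inequality of (\ref{range}) remains. Its sole role is to define the product $\rho_0u_0$.

\begin{corollary}\label{cor}
Let $\rho_0$ be bounded above and away from zero. Theorem \ref{main} applies with $m_0=\rho_0u_0$ in each of the following cases:
\begin{enumerate}
\item[(a)] $\rho_0-\bar\rho\in B^{N/p}_{p,\infty}$ and $u_0\in B^{N/p_1-1}_{p_1,1}$, with $p\in[1,\infty]$, $p_1\in[1,\infty)$ and $\frac1p+\frac1{p_1}>\frac1N$;
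\item[(b)] $u_0$ belongs to $B^{N/p_1-1}_{p_1,1}$ with $p_1<N$, to the Lorentz space $L^{N,1}$, or to $L^q$ with $N<q\leq\infty$.
\end{enumerate}
In particular, for zero external force, the solutions of \cite[Theorem 1]{H} are unique in the whole range (\ref{range}).
\end{corollary}

The same estimates give a continuation criterion.

\begin{theorem}\label{cont}
If the maximal existence time $T^*$ of the solution of Theorem \ref{main} is finite, then
$$\sup_{t<T^*}\big(\|\rho(t)\|_{L^\infty}+\|\rho^{-1}(t)\|_{L^\infty}\big)+\int_0^{T^*}\|u\|_{L^\infty}^2dt=\infty.$$
\end{theorem}

Finally, the third index $1$ in (\ref{emb}) cannot be increased, even for constant initial density.

\begin{theorem}\label{sharp}
There is a compactly supported field $m$, belonging to $B^{N/p-1}_{p,q}$ for all $p\in[1,\infty]$ and $q>1$, and in particular to $H^{N/2-1}$, with the following property. For any $\alpha\neq0$, any $\rho_0$ and any $T>0$, system (\ref{NS}) with $m_0=\alpha m$ has no solution in $\cX_T$.
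\end{theorem}

\begin{remark}
We do not treat external forces, which are allowed in \cite{H}, or vacuum, which is allowed in \cite{PV}. We make no claim about persistence of Besov regularity outside the known ranges. In particular, Theorem \ref{main} is compatible with \cite{CMZ,IO}, which concern continuity in the Besov norm of $(\rho-\bar\rho,u)$.
\end{remark}

Section \ref{s2} compares $\dmo$ with Besov spaces. Sections \ref{s3} and \ref{s4} deal with the linearized momentum equation and with the mass equation. Theorem \ref{main} and Corollary \ref{cor} are proved in Section \ref{s5}, and Theorems \ref{cont} and \ref{sharp} in Section \ref{s6}. The appendix contains two estimates on nearby flows.

\section{Besov spaces and the space $\dmo$}\label{s2}

We write $\|\cdot\|_q$ for the norm of $L^q(\R^N)$ and $L^aL^b$ for $L^a_tL^b_x$. Outside this section, constants depend only on $N,\mu,\lambda,M$ and $P$ unless otherwise stated. Given a centre $x_0$, we use the weights
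$$E_r(x)=\exp\sqrt{1+|x-x_0|^2/r^2}.$$
They satisfy $|\n^jE_r^{\pm1}|\leq Cr^{-j}E_r^{\pm1}$ for $j\leq2$ and $\|E_r^{-1}\|_2=Cr^{N/2}$. They vary by a bounded factor on balls of radius $r$.

\begin{proposition}\label{pair}
For $0<r\leq1$ and any centre,
\begin{equation}\label{pairing}
|\langle m,\phi\rangle|\leq C\omega_m(r)\,r^{N/2}\big(\|E_r\n\phi\|_2+r^{-1}\|E_r\phi\|_2\big).
\end{equation}
Moreover $\omega_m(r')\leq C\omega_m(r)$ if $r/2\leq r'\leq\min(2r,1)$. Here $C=C(N)$.
\end{proposition}

\begin{proof}
Take a partition of unity $(\chi_k)$ subordinate to a boundedly overlapping cover by balls of radius $r$, with $|\n\chi_k|\leq C/r$. Then $|\langle m,\phi\rangle|\leq\omega_m(r)r^{N/2}\sum_k\|\n(\chi_k\phi)\|_2$, and the Cauchy--Schwarz inequality gives (\ref{pairing}). The second claim follows from (\ref{pairing}) and Poincar\'e's inequality.
\end{proof}

Let $(\Delta_j)_{j\geq-1}$ be the nonhomogeneous Littlewood--Paley blocks, so that $\|m\|_{B^s_{p,q}}$ is the $\ell^q$ norm of $(2^{js}\|\Delta_jm\|_p)_j$. We refer to \cite{BCD} for Bernstein's inequalities and the usual embeddings.

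\begin{proposition}\label{besov}
We have $\omega_m(r)\leq Cr\|m\|_\infty$. If $2\leq p<\infty$ and $d_j=2^{j(N/p-1)}\|\Delta_jm\|_p$, then
\begin{equation}\label{omB}
\omega_m(r)\leq C\sum_{j\geq-1}d_j\min\big(2^jr,(2^jr)^{-N/p}\big).
\end{equation}
Consequently (\ref{emb}) holds.
\end{proposition}

\begin{proof}
The first bound follows from Poincar\'e's inequality, and it gives $\omega_{\Delta_jm}(r)\leq Cd_j2^jr$. For $j\geq0$ we can write $\Delta_jm=\dv G_j$ with $\|G_j\|_p\leq Cd_j2^{-jN/p}$. H\"older's inequality then gives $\omega_{\Delta_jm}(r)\leq Cr^{-N/p}\|G_j\|_p$. This proves (\ref{omB}). Integrating against $dr/r$ yields (\ref{emb}) for $p\geq2$, and the case $p<2$ follows by embedding.
\end{proof}

The next product law is of a standard type.

\begin{proposition}\label{prod}
Let $p\in[1,\infty]$, $p_1\in[1,\infty)$ and $\frac1p+\frac1{p_1}>\frac1N$. For some finite $q$, the product $au=\sum_ja\Delta_ju$ is continuous from $(L^\infty\cap B^{N/p}_{p,\infty})\times B^{N/p_1-1}_{p_1,1}$ to $B^{N/q-1}_{q,1}$.
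\end{proposition}

\begin{proof}
After increasing $p$ and $p_1$, we may assume that $\frac1s:=\frac1p+\frac1{p_1}\in(\frac1N,1]$. Fix a finite $q>\max(p_1,N)$, let $a$ have norm $1$, and put $d_j=2^{j(N/p_1-1)}\|\Delta_ju\|_{p_1}$. For $k>j-5$ we use $\|a\Delta_ju\|_q\leq Cd_j2^{j(1-N/q)}$. For $k\leq j-5$, only frequencies of $a$ of size $2^j$ contribute to $\Delta_k(a\Delta_ju)$, so its $L^s$ norm is at most $Cd_j2^{j(1-N/s)}$. By Bernstein's inequality, in both cases
$$2^{k(N/q-1)}\|\Delta_k(a\Delta_ju)\|_q\leq Cd_j2^{-\gamma|j-k|},\qquad\gamma=\min(1-N/q,\,N/s-1)>0.$$
It remains to sum over $j$ and $k$.
\end{proof}

Since $L^\infty\subset\dmo$ and the low frequencies of $a$ enter this proof only through $\|a\|_\infty$, the conclusion $au\in\dmo$ also holds for the homogeneous data of \cite{D14}.

\section{Estimates for a parabolic system with bounded density}\label{s3}

We call $(\rho,v)$ \emph{admissible} on a strip or a cylinder if
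$$M^{-1}\leq\rho\leq M,\qquad\p_t\rho+\dv(\rho v)=0,\qquad\|v\|_{L^2L^\infty}\leq c_0.$$
The constant $c_0\in(0,1]$ will be fixed in Lemma \ref{step}; until then we only use $c_0\leq1$. Admissibility is invariant under (\ref{scal}), and it implies that $\rho$ is weakly-$*$ continuous in time. We put $D_t=\p_t+v\cdot\n$ and
$$\cL u=\p_t(\rho u)+\sum_j\p_j(\rho v^ju)-\A u,\qquad\cL^*\phi=-\rho D_t\phi-\A\phi.$$
Let $W$ be the space of functions with $u,\n u,\n^2u,\p_tu\in L^2$ on the domain considered. It embeds in $C_tH^1_x$, and $\cL u=\rho D_tu-\A u$ for $u\in W$. Reversing time turns $\cL^*$ into an operator of the type $\cL$, so the results below also apply to $\cL^*$, backwards in time.

\subsection{Energy estimates}

\begin{proposition}\label{energy}
Let $(\rho,v)$ be admissible on $(s,s')\times\R^N$ with $s'-s\leq r^2$, and let $E=E_r^{\pm1}$. If $Eu_s\in H^1$ and $Eg\in L^2L^2$, the problem $\cL u=g$, $u(s)=u_s$, has a unique solution with $Eu\in W$. For any decomposition $g=g'+\dv G$,
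\begin{align}
\|Eu\|_{L^\infty L^2}+\|E\n u\|_{L^2L^2}&\leq C\big(\|Eu_s\|_2+\|Eg'\|_{L^1L^2}+\|EG\|_{L^2L^2}\big),\label{E1}\\
\|E\n u\|_{L^\infty L^2}+\|E(\p_tu,\n^2u)\|_{L^2L^2}&\leq C\big(\|E\n u_s\|_2+r^{-1}\|Eu_s\|_2+\|Eg\|_{L^2L^2}\big).\label{E2}
\end{align}
\end{proposition}

\begin{proof}
By scaling we take $r=1$. The function $U=Eu$ solves $\cL U=Eg+\mathcal RU$, where $|\mathcal RU|\leq C(|\n U|+(1+|v|)|U|)$. The form $a(U)=-\int\A U\cdot U$ is equivalent to $\|\n U\|_2^2$. Testing with $U$ and using the continuity equation, we get
$$\frac12\frac d{dt}\int\rho|U|^2+a(U)=\int(Eg+\mathcal RU)\cdot U.$$
Testing with $\p_tU$, we get
$$\int\rho|\p_tU|^2+\frac d{dt}a(U)\leq C(1+\|v\|_\infty^2)\|U\|_{H^1}^2+C\|Eg\|_2^2.$$
Gronwall's lemma and the bound $\|\n^2U\|_2\leq C\|\A U\|_2$ give (\ref{E1}) and (\ref{E2}). These bounds are uniform when $(\rho,\rho v,\mathcal R)$ is replaced by $(1-\theta+\theta\rho,\theta\rho v,\theta\mathcal R)$ with $0\leq\theta\leq1$. For $\theta=0$ the coefficients are constant, so existence follows by the method of continuity.
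\end{proof}

By uniqueness, the solution does not depend on the weight. We also need a local form of these estimates. Let $Q_r=(t_0-r^2,t_0)\times B(x_0,r)$, and let $[u]_r$ be the quadratic mean of $u$ on $Q_r$. For $r'<r$ and $u\in W(Q_r)$,
\begin{equation}\label{loc}
\|u\|_{W(Q_{r'})}\leq C_{r,r'}\big([u]_r+[\cL u]_r\big).
\end{equation}
Indeed, let $\chi$ be a cutoff vanishing near the parabolic boundary. Test the equation with $\chi^2u$, and bound the drift term by $C\|u\|_{L^2(B(x_0,r))}^2+C\|v\|_\infty^2\|\chi u\|_2^2$. Gronwall's lemma controls $u$ in $L^\infty L^2\cap L^2H^1$ on an intermediate cylinder. For a second cutoff $\tilde\chi$ supported there, $\cL(\tilde\chi u)$ is therefore controlled in $L^2L^2$, and (\ref{E2}) applies.

\subsection{Interior estimates}

\begin{lemma}\label{step}
There are $c_0\in(0,1]$, $C_0\geq1$ and $\theta>0$, with $C_0\theta^{1/4}\leq1/2$, such that the following holds. Let $(\rho,v)$ be admissible on $Q_1$, let $u\in W(Q_1)$, and let $A\geq[u]_1+c_0^{-1}[\cL u]_1$. Then there is an affine function $\ell$ of $x$ alone such that
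$$|\ell(x_0)|+|\n\ell|\leq C_0A,\qquad[u-\ell]_\theta\leq\theta^{3/2}A.$$
\end{lemma}

\begin{proof}
First let $\rho=\rho(x)$, and let $u$ solve $\rho\p_tu=\A u$ in $Q_{1/2}$ with $\|u\|_{W(Q_{1/2})}\leq C_{1,1/2}$. Backward difference quotients in time solve the same system. Applying (\ref{loc}) on nested cylinders, we bound every $\p_t^ku$ in $L^\infty L^2(Q_{1/4})$. At each fixed time we have $\A\p_t^ku=\rho\,\p_t^{k+1}u$. We apply the interior $W^{2,q}$ estimates for $\A$ and Sobolev's embedding finitely many times. This bounds $\p_tu$ in $L^\infty(Q_{1/8})$, and $u(t)$ in $W^{2,4N}\subset C^{1,3/4}$ on $B(x_0,1/8)$. Let $\ell$ be the first order Taylor polynomial of $u(t_0)$ at $x_0$. For some $C_0=C_0(N,\mu,\lambda,M)\geq1$,
$$|\ell(x_0)|+|\n\ell|\leq C_0,\qquad[u-\ell]_\theta\leq C_0\theta^{7/4}\quad\text{for }\theta\leq1/8.$$
We fix $\theta=(2C_0)^{-4}$, so that $[u-\ell]_\theta\leq\theta^{3/2}/2$.

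Suppose now that the lemma fails for $c_0=1/n$ and every $n$, with counterexamples $(\rho_n,v_n,u_n)$ normalized by $A=1$. By (\ref{loc}), a subsequence of $u_n$ converges to some $u$, weakly in $W(Q_{1/2})$ and strongly in $L^2(Q_{1/2})$. We may also assume that $\rho_n\rightharpoonup\rho$ weakly-$*$. Since $\rho_nv_n\to0$ in $L^2$, the limit $\rho$ is independent of time. Passing to the limit in the conservative form of $\cL$ gives $\rho\p_tu=\A u$. The function $\ell$ constructed above then works for $u_n$ when $n$ is large, a contradiction.
\end{proof}

\begin{proposition}\label{interior}
Let $(\rho,v)$ be admissible on $Q_r$, let $u\in W(Q_r)$, and let $g=\cL u$.
\begin{enumerate}
\item[(i)] If $g=0$, then $\|u\|_{L^\infty(Q_{r/2})}\leq C[u]_r$.
\item[(ii)] If $r\|v\|_{L^\infty(Q_r)}\leq1$, then $\|\n u\|_{L^\infty(Q_{r/2})}\leq C\big(r^{-1}[u]_r+r\|g\|_{L^\infty(Q_r)}\big)$.
\end{enumerate}
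\end{proposition}

\begin{proof}
By translation, scaling and Lebesgue's differentiation theorem, it suffices to take $r=1$ and to bound $[u]_{\theta^k}$, respectively $[\n u]_{\theta^k/2}$, uniformly in $k$.

(i) Constants solve $\cL u=0$, and $\theta^{3/2}+C_0\theta\leq\theta^{1/2}$. Iterating Lemma \ref{step} therefore yields constants $\gamma_k$ with $\gamma_0=0$, $[u-\gamma_k]_{\theta^k}\leq\theta^{k/2}[u]_1$ and $|\gamma_{k+1}-\gamma_k|\leq C_0\theta^{k/2}[u]_1$. The claim follows.

(ii) We construct affine functions $\ell_k$, starting from $\ell_0=0$. Put
$$e_k=\theta^{-k}[u-\ell_k]_{\theta^k},\qquad A_k=e_k+c_0^{-1}\theta^k\big(\|g\|_{L^\infty}+M|\n\ell_k|\big).$$
Since $\cL(u-\ell_k)=g-\rho v\cdot\n\ell_k$, the lemma rescaled to $Q_{\theta^k}$ provides $\ell_{k+1}$ with $e_{k+1}\leq A_k/2$ and $|\n\ell_{k+1}|\leq|\n\ell_k|+C_0A_k$. Thus $S_k=|\n\ell_k|+2C_0e_k+\|g\|_{L^\infty}$ satisfies $S_{k+1}\leq(1+C\theta^k)S_k$, and so $S_k\leq CS_0$. Finally (\ref{loc}), rescaled and applied to $u-\ell_k$, gives $[\n u]_{\theta^k/2}\leq CS_k$.
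\end{proof}

As $W\subset C_tH^1_x$, these bounds hold on each time slice, including the top one.

On a strip $I\times\R^N$, let $\cH$ be the space of functions $g$ with $E_1^{-1}g\in L^2L^2$. For $g\in\cH$, let $\cS g$ be the solution of $\cL u=g$ that vanishes at the initial time of $I$.

\begin{corollary}\label{S}
Let $(\rho,v)$ be admissible on $I\times\R^N$, with $|I|\leq r^2\leq1$ and $r|v|\leq1$. Then $\|\n\cS g\|_{\mathcal Z}\leq Cr\|g\|_{\mathcal Z}$ for $\mathcal Z=\cH$ and for $\mathcal Z=L^\infty(I\times\R^N)$.
\end{corollary}

\begin{proof}
The first case is (\ref{E1}). For the second, extend $\cS g$, $g$ and $v$ by zero to earlier times, and extend $\rho$ by its initial value. By (\ref{E1}) with the weight $E_r^{-1}$, we have $[\cS g]_r\leq Cr^2\|g\|_{L^\infty}$ on every cylinder with $t_0\in\bar I$. Now apply Proposition \ref{interior}(ii).
\end{proof}

\subsection{The dual problem and rough initial momenta}

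Given $t\leq1$ and an integer $n\geq0$, set $r_k=2^{-k}\sqrt t$. We divide $[0,t]$ into the intervals
$$J_k=[t-r_k^2,t-r_{k+1}^2]\quad(0\leq k<n),\qquad J_n=[t-r_n^2,t].$$

\begin{proposition}\label{dual}
Let $(\rho,v)$ be admissible on $(0,t)\times\R^N$. Let $\varphi\in C_c^\infty(B(x_0,r_n))$ satisfy $|\varphi|+r_n|\n\varphi|\leq r_n^{-N}$, and let $\phi$ solve $\cL^*\phi=0$, $\phi(t)=\varphi$. Then, for $0\leq k\leq n$,
\begin{equation}\label{D1}
r_k^{-1}\|E_{r_k}\phi\|_{L^\infty(J_k;L^2)}+\|E_{r_k}\n\phi\|_{L^\infty(J_k;L^2)}+\|E_{r_k}\n^2\phi\|_{L^2(J_k;L^2)}\leq Cr_k^{-1-N/2}.
\end{equation}
In particular,
\begin{equation}\label{D2}
\|\phi\|_{L^\infty L^1}\leq C,\qquad\|\n\phi\|_{L^1L^1}\leq C\sqrt t,\qquad\|\n^2\phi\|_{L^2(J_k;L^1)}\leq Cr_k^{-1}.
\end{equation}
\end{proposition}

\begin{proof}
For $k\geq n-2$, (\ref{D1}) follows directly from Proposition \ref{energy}. Otherwise let $r=r_k$ and $s=t-r^2/16$. Given $\xi\in C_c^\infty$, solve $\cL u=0$ with $u(s)=\xi$. The integral $\int\rho u\cdot\phi$ is constant in time, and $\varphi$ is supported in $B(x_0,r/8)$. Proposition \ref{interior}(i) on $Q_{r/4}$ and (\ref{E1}) give
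$$\Big|\int\rho(s)\phi(s)\cdot\xi\Big|\leq C\|u(t)\|_{L^\infty(B(x_0,r/8))}\leq Cr^{-N/2}\|E_r^{-1}\xi\|_2.$$
Hence $\|E_r\phi(s)\|_2\leq Cr^{-N/2}$. By (\ref{E1}) the same bound holds on $[t-r^2,s]$, and there is $s'\in(t-r^2/4,s)$ with $\|E_r\n\phi(s')\|_2\leq Cr^{-1-N/2}$. Applying (\ref{E2}) backwards from $s'$ proves (\ref{D1}). The Cauchy--Schwarz inequality gives (\ref{D2}).
\end{proof}

\begin{proposition}\label{lin}
Let $(\rho,v)$ be admissible on $(0,T)\times\R^N$ with $T\leq1$. Let $\pi$ be bounded, and let $\omega_{m_0}(1)<\infty$. Then
\begin{equation}\label{linpb}
\cL u+\n\pi=0,\qquad\rho u|_{t=0}=m_0,
\end{equation}
has exactly one distributional solution $u\in\cH$. The momentum $\rho u$ is continuous from $[0,T]$ to $\mathcal D'$, and for every $t\in(0,T]$,
\begin{equation}\label{sup}
\sqrt t\,\|\rho u(t)\|_\infty\leq C\big(\omega_{m_0}(\sqrt t)+t\|\pi\|_{L^\infty}\big).
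\end{equation}
Moreover $\n u\in\cH$ on $(s,T)\times\R^N$ for every $s>0$.
\end{proposition}

\begin{proof}
By density and (\ref{pairing}), a function $u\in\cH$ solves (\ref{linpb}) if and only if
$$\iint u\cdot\cL^*\phi=\langle m_0,\phi(0)\rangle+\iint\pi\dv\phi$$
for all $\phi$ with $E_1\phi\in W$ and $\phi(T)=0$. By Proposition \ref{energy}, $\cL^*$ is an isomorphism from this space onto the dual of $\cH$. This gives existence and uniqueness.

The equation implies the weak continuity of $\rho u$. For $0\leq s<t\leq T$ and $\phi\in C_c^\infty([s,t]\times\R^N)$, it gives
\begin{equation}\label{id}
\langle\rho u(t),\phi(t)\rangle-\langle\rho u(s),\phi(s)\rangle=\int_s^t\!\!\int(\pi\dv\phi-u\cdot\cL^*\phi).
\end{equation}
For $s=0$ this extends to the function $\phi$ of Proposition \ref{dual}, by approximating $\phi-\varphi$ with test functions that vanish at time $t$. We use (\ref{pairing}) with $r=\sqrt t$, (\ref{D1}) with $k=0$, and (\ref{D2}), and obtain
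$$|\langle\rho u(t),\varphi\rangle|\leq Ct^{-1/2}\omega_{m_0}(\sqrt t)+C\sqrt t\,\|\pi\|_{L^\infty}.$$
This is uniform in $n$ and $x_0$. Letting $\varphi$ run through an approximate identity proves (\ref{sup}).

By (\ref{sup}) and density, (\ref{id}) now holds whenever $E_1\phi\in W$. Given $G\in C_c^\infty((s,T)\times\R^N)$, apply it on $[s,T]$ to the solution of $\cL^*\phi=\dv G$, $\phi(T)=0$. By (\ref{E1}), $|\iint u\cdot\dv G|$ is at most a constant independent of $G$ times $\|E_1G\|_{L^2L^2}$. This is the last assertion.
\end{proof}

\begin{remark}\label{bdd}
If $(\rho,u)\in\cX_T$ solves (\ref{NS}), then $\rho u(t)\in L^\infty$ for \emph{every} $t\in(0,T]$. Indeed, choose $s<t$ close to $t$ such that $\rho u(s)\in L^\infty$ and $\|u\|_{L^2(s,t;L^\infty)}\leq c_0$, and apply (\ref{sup}) on $[s,t]$.
\end{remark}

\section{The mass equation}\label{s4}

From now on $T\leq1$ and
$$\kappa(t)=\omega(\sqrt t)+\sqrt t,\qquad\e=\int_0^T\kappa(t)\frac{dt}t,$$
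where $\omega=\omega_{m_0}$, or $\omega=\sup_n\omega_{m_0^n}\geq\omega_{m_0}$ in the proof of Theorem \ref{main}(iii). By Proposition \ref{pair}, $\kappa$ varies by a bounded factor on each interval $[t/4,t]$. Hence, for $t\leq T$,
\begin{equation}\label{kap}
t\leq\sqrt t\leq\kappa(t),\qquad\sum_{j\geq0}\kappa(2^{-j}t)\leq C\e,\qquad\int_0^T\kappa^2\frac{dt}t\leq C\e^2.
\end{equation}
Under the hypotheses of Theorem \ref{main}, $\e\to0$ as $T\to0$. We consider velocity fields such that, for almost every $t$,
\begin{equation}\label{VR}
\sqrt t\,\|v(t)\|_\infty+t\,\|\dv v(t)\|_\infty+t\sup_{x\neq x'}\frac{|v(t,x)-v(t,x')|}{|x-x'|\log(e+\sqrt t/|x-x'|)}\leq R\,\kappa(t).
\end{equation}
The following facts are classical.

\begin{proposition}\label{flow}
Assume (\ref{VR}) and $\e<\infty$. Then $v$ has a unique flow of homeomorphisms $X(t,\cdot)$, and $|X(t,y)-y|\leq R\e\sqrt t$. Define $X_\#\beta$ by $\int\xi\,X_\#\beta\,dx=\int\xi(X)\beta\,dy$. Then:
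\begin{enumerate}
\item[(i)] $(X_\#\beta)\circ X=\beta\exp\big(-\int_0^t(\dv v)\circ X\,ds\big)$.
\item[(ii)] If $\beta$ is bounded and $\p_t\beta\in L^1_{loc}$, then $\p_tX_\#\beta+\dv(vX_\#\beta)=X_\#\p_t\beta$.
\item[(iii)] If $\xi\in H^1_{loc}$ in $(t,x)$, then $\p_t(\xi\circ X)=(D_t\xi)\circ X$.
\item[(iv)] If $\n v\in L^1_{loc}([0,T]\times\R^N)$, then $X_\#\rho_0$ is the only bounded solution of $\p_t\rho+\dv(\rho v)=0$ with initial value $\rho_0\in L^\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
Osgood's lemma gives the flow, and the locally uniform convergence to $X$ of the flows of the mollified fields. The Jacobians of these flows lie between $e^{-R\e}$ and $e^{R\e}$, and the mollified divergences converge in $L^1_{loc}$. So Liouville's formula passes to the limit, which gives (i). Statement (ii) follows by differentiating the definition, and (iii) by approximating $\xi$ with smooth functions and using (i). Statement (iv) is the uniqueness theorem of DiPerna and Lions \cite[Theorem II.2]{DL}.
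\end{proof}

We also use the renormalization theorem of \cite{DL}. If $\rho\in[1/M,M]$ solves the continuity equation and $v,\n v\in L^2_{loc}$, then
\begin{equation}\label{ren}
\p_tP(\rho)+\dv(P(\rho)v)=q\dv v\qquad\text{with }|q|\leq C.
\end{equation}
For $P\in C^1$ one has $q=P(\rho)-\rho P'(\rho)$. For Lipschitz $P$, mollify $P$ and take a weak-$*$ limit of the corresponding functions $q$.

\section{The proof of Theorem \ref{main}}\label{s5}

\subsection{Strategy: a localized effective velocity}

Fix a radial function $\eta\in C_c^\infty(B(0,1))$ with integral $1$, and set
$$\eta_t(x)=t^{-N/2}\eta(x/\sqrt t),\qquad K_t(x)=\frac{x}{|\mathbb S^{N-1}|\,|x|^N}\int_{|y|>|x|}\eta_t(y)\,dy.$$
The field $K_t$ is a gradient and is supported in $B(0,\sqrt t)$. It satisfies
\begin{equation}\label{K}
\dv K_t=\delta_0-\eta_t,\qquad|\n^jK_t(x)|\leq C|x|^{1-N-j}\quad(j\leq2),\qquad\p_tK_t=\frac x{2t}\,\eta_t.
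\end{equation}

Let $\pi$ and $v$ be bounded, locally in $t>0$, and assume that $h=\p_t\pi+\dv(\pi v)\in L^2_{loc}$. Assume also that $v$ satisfies (\ref{VR}) or that $\n v\in L^2_{loc}$. The distribution $\n K_t$ has compact support and a bounded Fourier transform, uniformly in $t$. Hence $\n K_t*\pi$ is bounded in $L^2$ on unit balls by $C\|\pi(t)\|_\infty$, and $K_t*\pi\in H^1_{loc}$ in $(t,x)$. Moreover,
\begin{equation}\label{DtK}
\begin{aligned}
D_t(K_t*\pi)&=K_t*h+\p_tK_t*\pi+\cC_t(v,\pi),\\
\cC_t(v,\pi)(x)&=\int\big((v(x)-v(x'))\cdot\n\big)K_t(x-x')\,\pi(x')\,dx'.
\end{aligned}
\end{equation}
Indeed, the last term is the commutator $\sum_j\big(v^j\p_jK_t*\pi-\p_jK_t*(v^j\pi)\big)$. The Dirac part of $\p_jK_t$ cancels in it, and the integral converges absolutely almost everywhere.

Let $u$ solve (\ref{linpb}), and define
$$z=\nu^{-1}K_t*\pi,\qquad w=u-z,\qquad F=\nu\dv u-\pi=\nu\dv w-\eta_t*\pi.$$
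Thus $w$ is the effective velocity and $F$ the effective viscous flux. If $|\pi|\leq C$, then (\ref{K}) gives
\begin{equation}\label{z}
|z|\leq C\sqrt t,\qquad|\dv z|\leq C,\qquad|z(x)-z(x')|\leq C|x-x'|\log\big(e+\sqrt t/|x-x'|\big).
\end{equation}
Since $\A z=\n\pi-\n\eta_t*\pi$, formula (\ref{DtK}) yields
\begin{equation}\label{Lw}
\cL w=g_0-\nu^{-1}\rho\big(K_t*h+\cC_t(v,\pi)\big),\qquad g_0=-\n\eta_t*\pi-\nu^{-1}\rho\,\p_tK_t*\pi,
\end{equation}
with $|g_0|\leq Ct^{-1/2}$.

The next proposition shows that $w$ is Lipschitz. Case (a) will serve to construct a solution. Case (b) shows that every solution in $\cX_T$ has the same regularity. The proposition does not require $\e<\infty$.

\begin{proposition}\label{eff}
Let $(\rho,v)$ be admissible on $(0,T)\times\R^N$ with $\sqrt t\,\|v(t)\|_\infty\leq1/2$. Let $|\pi|\leq C$, and let $u\in\cH$ solve (\ref{linpb}). Assume one of the following:
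\begin{enumerate}
\item[(a)] $v$ satisfies (\ref{VR}), $|h|\leq CR\kappa(t)/t$, and $RT\leq1$;
\item[(b)] $v=u$, $\pi=P(\rho)$, and $T$ is less than a sufficiently small constant.
\end{enumerate}
Then, for a constant $C_1\geq1$ independent of $R$, the field $u$ satisfies (\ref{VR}) with $C_1$ in place of $R$, and
\begin{equation}\label{Lip}
\|\n w(t)\|_\infty+\|F(t)\|_\infty\leq C_1\kappa(t)/t.
\end{equation}
Moreover $u\in H^1_{loc}$ in $(t,x)$ for $t>0$, and $f:=\rho D_tu=\A w-\n\eta_t*\pi$. For $\tau\leq T$, any interval $J\subset[\tau/2,\tau]$, any $r\geq|J|^{1/2}$ and any centre,
\begin{equation}\label{Mor}
\|E_r^{-1}(\p_tw,\n^2w,f)\|_{L^2(J;L^2)}\leq Cr^{N/2}\kappa(\tau)/\tau.
\end{equation}
\end{proposition}

\begin{proof}
By (\ref{sup}) and (\ref{z}), $|u|+|w|\leq C\kappa/\sqrt t$. We work on $I=(\tau/4,\tau)$. Let $\chi(t)\in[0,1]$ vanish near $\tau/4$, equal $1$ on $[\tau/2,\tau]$, and satisfy $|\chi'|\leq C/\tau$. Put $G=\cL(\chi w)=\rho\chi'w+\chi\cL w$. Whenever $G\in\cH$, the uniqueness in Proposition \ref{lin} shows that $\chi w=\cS G$. We claim that
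\begin{equation}\label{G}
|G|\leq C\kappa(\tau)\tau^{-3/2}.
\end{equation}

In case (a), $|K_t*h|+|\cC_t(v,\pi)|\leq CR\kappa t^{-1/2}\leq C\kappa t^{-3/2}$. So (\ref{G}) follows from (\ref{Lw}).

In case (b), Proposition \ref{lin} gives $\n u\in\cH$ on $I$, so $h=q\dv u$ by (\ref{ren}). Introduce the linear operator
$$\cB\xi=-\nu^{-1}\rho\big(K_t*(q\dv\xi)+\cC_t(\xi,\pi)\big).$$
We have $|\cC_t(\xi,\pi)(x)|\leq C\int_{|y|<\sqrt t}|y|^{-N}|\xi(x)-\xi(x-y)|\,dy$. Minkowski's inequality therefore gives $\|\cB\xi\|_{\mathcal Z}\leq C\sqrt\tau\,\|\n\xi\|_{\mathcal Z}$ for both $\mathcal Z=\cH$ and $\mathcal Z=L^\infty$. Hence $G\in\cH$, and
$$G=G_0+\cB\cS G,\qquad G_0=\rho\chi'w+\chi g_0+\chi\cB z.$$
By (\ref{z}), $|\cB z|\leq C\sqrt\tau$, so $G_0$ satisfies (\ref{G}). By Corollary \ref{S}, $\cB\cS$ has norm at most $C\tau\leq1/2$ on both spaces. Thus $G=\sum_{k\geq0}(\cB\cS)^kG_0$ in $\cH$, and the series also converges in $L^\infty$. This proves (\ref{G}).

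Corollary \ref{S} now gives $|\n w|\leq C\kappa(\tau)/\tau$ on $[\tau/2,\tau]$. Together with (\ref{z}), this proves (\ref{VR}) for $u$, and (\ref{Lip}). Since $w\in W$ locally and $z\in H^1_{loc}$, we also get $u\in H^1_{loc}$ and the formula for $f$.

For $r=|J|^{1/2}$, estimate (\ref{Mor}) follows from (\ref{Lip}), (\ref{G}) and (\ref{E2}), applied to $w-w(s,x_0)$ with $s=\inf J$. For larger $r$, sum the squared estimates over a cover of $\R^N$ by balls of radius $|J|^{1/2}$.
\end{proof}

\subsection{Proof of existence}

\subsubsection*{Construction of a map}

Take $R=C_1$, and take $T$ so small that $R\e$ is less than a small constant. Let $\Sigma$ be the set of pairs $(v,\bar F)$ such that $v$ satisfies (\ref{VR}) and $\|\bar F(t)\|_\infty\leq R\kappa(t)/t$. It is a nonempty closed convex subset of
$$\mathcal Y=L^1\big((0,T)\times\R^N;\,E_1^{-1}dx\,dt\big).$$
Given $(v,\bar F)\in\Sigma$, let $X$ be the flow of $v$. For almost every $y$, solve
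\begin{equation}\label{ode}
\nu\,\p_t\log\sigma=-\bar F\circ X-P(\sigma),\qquad\sigma|_{t=0}=\rho_0.
\end{equation}
Then set
$$\rho=X_\#\rho_0,\qquad\pi=X_\#\big(\rho_0P(\sigma)/\sigma\big).$$

\subsubsection*{Uniform bounds}

Since $R\e$ is small, $\sigma$ exists on $[0,T]$, and both $\sigma$ and $\rho$ stay in $[1/M,M]$. By (\ref{kap}), the pair $(\rho,v)$ is admissible, $\sqrt t\,\|v(t)\|_\infty\leq1/2$ and $RT\leq1$. By Proposition \ref{flow}, $|\pi|\leq C$ and $|h|\leq CR\kappa/t$, with $C$ independent of $R$. Let $u$ solve (\ref{linpb}). Proposition \ref{eff}(a) shows that
$$\Gamma(v,\bar F)=(u,F),\qquad F=\nu\dv u-\pi,$$
defines a map from $\Sigma$ to itself.

\subsubsection*{Compactness and continuity}

On compact subsets of $(0,T]\times\R^N$, $w$ is bounded in $W$ by (\ref{Mor}), $z$ is bounded in $H^1$ by (\ref{DtK}), and $\eta_t*\pi$ is uniformly Lipschitz in $(t,x)$. By the Aubin--Lions lemma, $u=w+z$ and $F=\nu\dv w-\eta_t*\pi$ range over relatively compact subsets of $L^2$ there. Both are dominated by $R\kappa(t)/t\in\mathcal Y$. Hence $\Gamma(\Sigma)$ is relatively compact in $\mathcal Y$.

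Let $(v_n,\bar F_n)\to(v,\bar F)$ in $\Sigma$. By equicontinuity, $v_n\to v$ in $L^1(0,T;L^\infty_{loc})$. Osgood's lemma then gives $X_n\to X$ locally uniformly. The Jacobians are bounded above and below, so by approximating $\bar F$ with continuous functions we find that $\bar F_n\circ X_n\to\bar F\circ X$ in $L^1_{loc}([0,T]\times\R^N)$. By (\ref{ode}) and Gronwall's lemma, $\sigma_n\to\sigma$ in $L^\infty_tL^1_{loc}$. It follows that $\rho_n\rightharpoonup\rho$ and $\pi_n\rightharpoonup\pi$ weakly-$*$.

Consider a subsequence along which $\Gamma(v_n,\bar F_n)$ converges in $\mathcal Y$. The fields $u_n$ and $v_n$ are dominated by $R\kappa/\sqrt t\in L^2(0,T)$, so they converge in $L^2_{loc}([0,T]\times\R^N)$. We can therefore pass to the limit in (\ref{linpb}) and in $F_n=\nu\dv u_n-\pi_n$. By the uniqueness in Proposition \ref{lin}, the limit is $\Gamma(v,\bar F)$. Thus $\Gamma$ is continuous.

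\subsubsection*{Identification of the pressure}

By Schauder's theorem, $\Gamma$ has a fixed point. There $v=u$ and $\bar F=\nu\dv u-\pi$. Put $\tilde\sigma=\rho\circ X$. Proposition \ref{flow}(i) gives $\pi\circ X=\tilde\sigma P(\sigma)/\sigma$ and $\nu\p_t\log\tilde\sigma=-(\bar F+\pi)\circ X$. Subtracting (\ref{ode}), we obtain
$$\nu\,\p_t\log(\tilde\sigma/\sigma)=P(\sigma)(1-\tilde\sigma/\sigma),\qquad(\tilde\sigma/\sigma)|_{t=0}=1.$$
Hence $\tilde\sigma=\sigma$ and $\pi=P(\rho)$. So $(\rho,u)$ solves (\ref{NS}), and Theorem \ref{main}(i) is proved.

\subsection{Proof of uniqueness}\label{uniq}

Let $(\rho_1,u_1)$ and $(\rho_2,u_2)$ be solutions in $\cX_T$ with the same data. Enlarge $M$ so that $1/M\leq\rho_i\leq M$. It is enough to prove that they agree on some interval $[0,T']$ with $T'>0$. Indeed, $(\rho_i,\rho_iu_i)$ is weakly continuous in time, and by Remark \ref{bdd} and (\ref{emb}) the argument can be restarted at any later time.

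We may therefore assume that $T\leq1/20$, that both pairs are admissible, and that $\e$ is as small as we wish. By (\ref{sup}), Proposition \ref{eff}(b) applies to both solutions. We attach the index $i$ to the corresponding objects, and write $P_i=P(\rho_i)$. Since $\n u_i=\n w_i+\n z_i\in L^1_{loc}([0,T]\times\R^N)$, Proposition \ref{flow}(iv) gives $\rho_i=X_{i\#}\rho_0$. Set
$$U_i=u_i\circ X_i,\qquad\sigma_i=\rho_i\circ X_i,\qquad\beta_i=P(\sigma_i)/\sigma_i,\qquad\Psi=X_1\circ X_2^{-1}.$$
Then $P_i=X_{i\#}(\rho_0\beta_i)$ and $|\p_t\beta_i|\leq C\kappa/t$.

Fix a parameter $\delta\in(0,1/20]$, put $L=\log(1/\delta)$, and define
\begin{gather*}
Y(t)=\delta+\sup_{0<s\leq t}\frac{\|X_1(s)-X_2(s)\|_\infty}{\sqrt s},\\
V(t)=\sqrt t\,\|U_1(t)-U_2(t)\|_\infty,\qquad b(t)=\sup_{s\leq t}\|\sigma_1(s)-\sigma_2(s)\|_\infty.
\end{gather*}
All constants below are independent of $\delta$ and $T$. We have $V\leq C\kappa$, $b\leq M$ and $Y\leq1/10$. Since $\p_tX_i=U_i$,
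\begin{equation}\label{Y}
Y(t)\leq\delta+\sup_{\tau\leq t}\frac1{\sqrt\tau}\int_0^\tau V(s)\frac{ds}{\sqrt s}.
\end{equation}
The bound (\ref{VR}) for $u_2$, and the formula $\eta_t*P_i(x)=\int\eta_t(x-X_i)\rho_0\beta_i\,dy$, give
\begin{equation}\label{eul}
\sqrt t\,\|u_1-u_2\|_\infty\leq V+C\kappa LY,\qquad\|\eta_t*(P_1-P_2)\|_\infty\leq C(b+Y).
\end{equation}

In Lagrangian variables, (\ref{DtK}) reads $\p_t\cK_i[\beta]=\cK_i[\p_t\beta]+\dot\cK_i[\beta]$, where
\begin{equation}\label{KK}
\begin{aligned}
\cK_i[\beta](y)&=\int K_t\big(X_i(y)-X_i(y')\big)\,\beta(y')\rho_0(y')\,dy',\\
\dot\cK_i[\beta](y)&=\int\Big(\p_tK_t+\big(U_i(y)-U_i(y')\big)\cdot\n K_t\Big)\big(X_i(y)-X_i(y')\big)\,\beta(y')\rho_0(y')\,dy'.
\end{aligned}
\end{equation}
These operators are estimated in Lemma \ref{ker} of the appendix. As $z_i\circ X_i=\nu^{-1}\cK_i[\beta_i]$, we may write
\begin{equation}\label{split}
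U_1-U_2=\big(w_1-w_2\circ\Psi^{-1}+\tilde z\big)\circ X_1+Z,
\end{equation}
where the compression part $\tilde z$ and the displacement part $Z$ are given by
$$\tilde z=\nu^{-1}K_t*\tilde\pi,\qquad\tilde\pi=X_{1\#}\big(\rho_0(\beta_1-\beta_2)\big),\qquad Z=\nu^{-1}(\cK_1-\cK_2)[\beta_2].$$
We have $|\tilde\pi|\leq Cb$. Lemma \ref{ker} and the bound $|\p_t\beta_2|\leq C/t$ give
\begin{equation}\label{Z}
\|Z\|_\infty\leq C\sqrt t,\qquad\|\p_tZ\|_\infty\leq Ct^{-1/2}\min\big(1,L(LY+V)\big).
\end{equation}

\subsubsection*{First step: the difference of the velocities}

We claim that
\begin{equation}\label{V}
V(t)\leq C\Big(\e Y(t)+\kappa(t)LY(t)+t\,b(t)+\sqrt t\int_0^t\|\p_sZ\|_\infty ds\Big).
\end{equation}
Fix $t$ and $x_0$. Choose $n$ with $2^{-n-1}<Y(t)\leq2^{-n}$. Then $1\leq n\leq CL$, and for $s\leq t$,
\begin{equation}\label{disp}
|\Psi^{\pm1}(s,x)-x|\leq\sqrt s\,Y(t)\leq r_n.
\end{equation}
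Let $\phi$ be as in Proposition \ref{dual} for the pair $(\rho_1,u_1)$. For $\varphi$ we take an arbitrary unit vector times a nonnegative function whose integral is at least $c(N)>0$. Consider
$$\Lambda(s)=\int\rho_0\,(U_1-U_2-Z)\cdot(\phi\circ X_1)\,dy.$$
By Proposition \ref{flow}(iii), (\ref{Mor}) and the exponential decay of $\phi$, this function is locally absolutely continuous on $(0,t]$. Using $\rho_iD_tu_i=f_i$, $\rho_1D_t\phi=-\A\phi$ and (\ref{split}), we get
$$\Lambda'=\int f_1\cdot\phi-\int f_2\cdot(\phi\circ\Psi)-\int\big(w_1-w_2\circ\Psi^{-1}+\tilde z\big)\cdot\A\phi-\int\rho_0\,\p_sZ\cdot(\phi\circ X_1).$$
Now $f_1-f_2=\A(w_1-w_2)-\n\eta_s*(P_1-P_2)$ and $\A\tilde z=\n(\tilde\pi-\eta_s*\tilde\pi)$. The terms containing $w_1$ cancel, and $\Lambda'=T_1+T_2+T_3+T_4$ with
\begin{align*}
T_1&=\int(w_2\circ\Psi^{-1}-w_2)\cdot\A\phi,&T_2&=\int f_2\cdot(\phi-\phi\circ\Psi),\\
T_3&=\int\big(\eta_s*(P_1-P_2)+\tilde\pi-\eta_s*\tilde\pi\big)\dv\phi,&T_4&=-\int\rho_0\,\p_sZ\cdot(\phi\circ X_1).
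\end{align*}

\emph{The term $T_1$.} By (\ref{Lip}) and (\ref{disp}), $|w_2\circ\Psi^{-1}-w_2|\leq C\kappa(s)s^{-1/2}Y(t)$. The norm of $\kappa(s)s^{-1/2}$ in $L^2(J_k)$ is at most $C\e$ for $k=0$, and at most $C\kappa(t)r_k/\sqrt t$ for $k\geq1$. By (\ref{D2}),
\begin{equation}\label{T1}
\int_0^t|T_1|\,ds\leq Ct^{-1/2}\big(\e+n\kappa(t)\big)Y(t).
\end{equation}

\emph{The term $T_2$.} For $s\in J_k$, Lemma \ref{comp}, (\ref{disp}) and (\ref{D1}) give
$$|T_2(s)|\leq C\sqrt s\,Y(t)\,r_k^{-1-N/2}\|E_{r_k}^{-1}f_2(s)\|_2.$$
For $k\geq1$ we apply (\ref{Mor}) with $\tau=t$ and $r=r_k$, and find $\int_{J_k}|T_2|\leq C\kappa(t)Y(t)/\sqrt t$. We cut $J_0$ into dyadic intervals $[\tau/2,\tau]$. By (\ref{Mor}) with $r=\sqrt t$, each contributes at most $C\kappa(\tau)Y(t)/\sqrt t$. In view of (\ref{kap}), $T_2$ also satisfies (\ref{T1}).

\emph{The terms $T_3$ and $T_4$.} By (\ref{eul}) and (\ref{D2}),
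$$\int_0^t(|T_3|+|T_4|)\,ds\leq C\sqrt t\,\big(b(t)+Y(t)\big)+C\int_0^t\|\p_sZ\|_\infty ds.$$

\emph{The initial value.} We have
$$\Lambda(s)=\int(\rho_1u_1-\rho_2u_2)\cdot\phi+\int\rho_2u_2\cdot(\phi-\phi\circ\Psi)-\int\rho_0Z\cdot(\phi\circ X_1).$$
By (\ref{id}), both $\int\rho_iu_i\cdot\phi$ tend to $\langle m_0,\phi(0)\rangle$ as $s\to0$. The second integral is $O(\kappa(s)/\sqrt t)$ by Lemma \ref{comp}, and the third is $O(\sqrt s)$. Thus $\Lambda(0^+)=0$.

\emph{The final value.} We have
$$\Lambda(t)=\int\rho_1(u_1-u_2\circ\Psi^{-1})\cdot\varphi+O(\|Z(t)\|_\infty),\qquad\|Z(t)\|_\infty\leq\int_0^t\|\p_sZ\|_\infty ds.$$
By (\ref{VR}) and (\ref{disp}), the oscillation of $u_1-u_2\circ\Psi^{-1}=(U_1-U_2)\circ X_1^{-1}$ on $B(x_0,r_n)$ is at most $C\kappa(t)LY(t)/\sqrt t$. Since $\rho_1\geq1/M$, and since $x_0$ and the direction of $\varphi$ are arbitrary, the preceding bounds prove (\ref{V}).

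\subsubsection*{Second step: the difference of the densities}

When $K_t$, $\cK_i$ or $\dot\cK_i$ acts on a vector field, we contract the vector indices. Convolving $f_i=\A u_i-\n P_i$ with the gradient field $K_t$ gives
\begin{equation}\label{KF}
K_t*f_i=F_i-\eta_t*F_i.
\end{equation}
Moreover $(K_t*f_i)\circ X_i=\cK_i[\p_tU_i]$ and $\nu\p_t\log\sigma_i=-F_i\circ X_i-P(\sigma_i)$. Therefore
\begin{equation}\label{theta}
\p_t\big(\nu\log\sigma_i+\cK_i[U_i]\big)=\dot\cK_i[U_i]-(\eta_t*F_i)\circ X_i-P(\sigma_i).
\end{equation}
Note that $|\cK_i[U_i]|\leq C\kappa(t)\to0$ as $t\to0$. Lemma \ref{ker} and the bound $|U_2|\leq C\kappa/\sqrt t$ give
$$\|\cK_1[U_1]-\cK_2[U_2]\|_\infty\leq C(V+LY),\qquad t\,\|\dot\cK_1[U_1]-\dot\cK_2[U_2]\|_\infty\leq C\big(V+\kappa L(LY+V)\big).$$
Next, $\eta_t*F_i=\nu\n\eta_t*u_i-\eta_t*P_i$ and $|\n\eta_t*F_2|\leq C\kappa t^{-3/2}$. So (\ref{eul}) gives
$$t\,\|(\eta_t*F_1)\circ X_1-(\eta_t*F_2)\circ X_2\|_\infty\leq C(V+\kappa LY+tb).$$
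We subtract the two identities (\ref{theta}), integrate in time, and absorb the term $CTb(t)$. This yields
\begin{equation}\label{b}
b(t)\leq C\Big(\sup_{s\leq t}V(s)+LY(t)+\int_0^t\big(V+\kappa L(LY+V)\big)\frac{ds}s\Big).
\end{equation}

\subsubsection*{Third step: a gain near the initial time}

To handle the term $\int_0^tV\,ds/s$ in (\ref{b}), we first show that
\begin{equation}\label{gain}
V(t)\leq C\sqrt t.
\end{equation}
The bounds $b\leq M$ and $\|\p_sZ\|_\infty\leq Cs^{-1/2}$ turn (\ref{V}) into $V\leq C(\e Y+\kappa LY+t)$. Insert this into (\ref{Y}) and absorb $C\e Y(t)$:
$$Y(t)\leq C(\delta+t)+CL\int_0^t\kappa Y\frac{ds}s.$$
Gronwall's lemma gives $Y(t)\leq C(\delta+t)\delta^{-C\e}$, and we may assume that $C\e\leq1/4$. Since $V$ does not depend on $\delta$, for a given $t$ we can choose $\delta=t$. Then $V(t)\leq Ct^{3/4}\log(1/t)$, which implies (\ref{gain}).

\subsubsection*{Fourth step: conclusion}

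Let $\delta$ be arbitrary again. The displacement carries two logarithms in (\ref{b}), so we give it the weight $L$ and consider the bounded nondecreasing function
$$H(t)=LY(t)+b(t)+L\int_0^t(LY+V)\frac{ds}{\sqrt s}.$$
By (\ref{V}), (\ref{Z}) and (\ref{kap}),
\begin{equation}\label{VH}
V\leq C(\e Y+\kappa H)\leq C\e H.
\end{equation}
We estimate the three terms of $H$ in turn. Inserting the first inequality of (\ref{VH}) into (\ref{Y}) gives
$$LY(t)\leq CL\delta+CL\int_0^t\kappa H\frac{ds}s.$$
The integral term of $H$ is at most $CL\int_0^t\kappa H\frac{ds}s$, because $s^{-1/2}\leq\kappa(s)/s$. For $b$ we use (\ref{b}). There, (\ref{gain}) for $s\leq\delta^2$ and (\ref{VH}) for $s>\delta^2$ give
$$\int_0^tV\frac{ds}s\leq C\delta+C\e\int_0^t\mathbf 1_{\{s>\delta^2\}}H\frac{ds}s.$$
Adding these bounds and absorbing $\sup_{s\leq t}V\leq C\e H(t)$, we arrive at
$$H(t)\leq CL\delta+C\int_0^t\big(L\kappa(s)+\e\mathbf 1_{\{s>\delta^2\}}\big)H(s)\frac{ds}s.$$
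The expression in parentheses has integral at most $3\e L$ with respect to $ds/s$. Gronwall's lemma therefore gives
$$H(T)\leq C\delta^{1-C\e}\log(1/\delta).$$
We may assume that $C\e<1$. Letting $\delta\to0$, we find $X_1=X_2$ on $[0,T]$. Hence $u_1=u_2$ and $\rho_1=\rho_2$, which proves Theorem \ref{main}(ii).

\subsection{Dependence on the data}

Take $\omega=\sup_n\omega_{m_0^n}$. The time $T$, the set $\Sigma$ and the compactness bounds of the existence proof are then independent of $n$. So every subsequence of the fixed points $(u^n,F^n)$ has a further subsequence that converges in $\mathcal Y$. The proof of the continuity of $\Gamma$ is unchanged if the data also vary, with $\rho_0^n\to\rho_0$ in $L^1_{loc}$ and $m_0^n\to m_0$ in $\mathcal D'$. The limit is thus a fixed point for the data $(\rho_0,m_0)$, and by uniqueness it corresponds to $(\rho,u)$.

As before, $u^n\to u$ in $L^2_{loc}$, $X^n\to X$ locally uniformly, and $\sigma^n\to\sigma$ in $L^\infty_tL^1_{loc}$. Hence $\rho^n\rightharpoonup\rho$ and $(\rho^n)^2=X^n_\#(\rho_0^n\sigma^n)\rightharpoonup\rho^2$, so that $\rho^n\to\rho$ in $L^2_{loc}$. This completes the proof of Theorem \ref{main}.\hfill$\Box$

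\subsection{Proof of Corollary \ref{cor}}

Case (a) follows from Proposition \ref{prod} and (\ref{emb}). Taking $p=\infty$ gives the first part of (b), since $L^\infty\subset B^0_{\infty,\infty}$. The spaces $L^q$ and $L^{N,1}$ are stable under multiplication by $\rho_0$, and for $N<q<\infty$ both embed in $B^{N/q-1}_{q,1}$. For $L^{N,1}$, this follows by real interpolation between the embeddings $L^s\subset B^{N/q-N/s}_{q,\infty}$, with $s$ on either side of $N$. Thus (\ref{emb}) applies in all cases, including $q=\infty$.

Finally, a solution given by \cite[Theorem 1]{H} has its density bounded above and away from zero. Its velocity lies in $L^\infty_TB^{-1}_{\infty,1}\cap L^1_TB^1_{\infty,1}\subset L^2_TL^\infty$. By its continuity in time and Proposition \ref{prod}, its momentum tends to $\rho_0u_0$ as $t\to0$. So it is a solution in $\cX_T$, and Theorem \ref{main}(ii) applies.\hfill$\Box$

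\section{Continuation criterion and nonexistence}\label{s6}

\subsection*{Proof of Theorem \ref{cont}}

If the quantity in the statement is finite, then $(\rho,u)\in\cX_{T^*}$. The weak limit $\rho(T^*)$ is bounded above and away from zero, and $\rho u(T^*)\in L^\infty\subset\dmo$ by Remark \ref{bdd}. Theorem \ref{main} provides a solution starting from these data. By weak continuity in time, the two solutions together form a solution on a longer interval, a contradiction.\hfill$\Box$

\subsection*{Proof of Theorem \ref{sharp}}

Let $\chi\in C_c^\infty$ be nonnegative and equal to $1$ near the origin. Set
$$a_j=\frac1{j\log j},\qquad\psi(x)=\sum_{j\geq3}a_j\chi(2^jx),\qquad m=\n\psi.$$
Since $\sum a_j=\infty$, we have $\psi(x)\to\infty$ as $x\to0$. On the other hand, the bound $\|\Delta_k(\chi(2^j\cdot))\|_1\leq C2^{-jN}\min(1,2^{(N+1)(j-k)})$ gives
$$2^{k(N-1)}\|\Delta_km\|_1\leq C\sum_{j\geq3}a_j2^{-|j-k|}\leq Ca_{k+4}.$$
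By Bernstein's inequality, $m\in B^{N/p-1}_{p,q}$ for all $p$ and all $q>1$.

Let $m_0=\alpha m$, and suppose that (\ref{NS}) has a solution in $\cX_T$. Constants may now depend on $\alpha$ and on this solution. By (\ref{omB}) with $p=2$, for small $t$,
\begin{equation}\label{loglog}
\kappa(t)\leq\frac C{\log(1/t)\,\log\log(1/t)}.
\end{equation}
In particular $\kappa(t)\to0$. After reducing $T$, (\ref{sup}) allows us to apply Proposition \ref{eff}(b), so $u$ satisfies (\ref{VR}).

We use the time-independent kernel $K_1$ and set $\Theta=K_1*(\rho u)$, with contracted indices. The computation leading to (\ref{theta}) gives, for $t>0$,
$$D_t(\nu\log\rho+\Theta)=\cC_1(u,\rho u)-\eta*F-P(\rho).$$
We have $|\eta*F|+|P(\rho)|\leq C(1+\|u\|_\infty)$, which is integrable in time. Splitting the next integral at $|y|=\sqrt t$ and using (\ref{VR}), we also have
$$|\cC_1(u,\rho u)|\leq C\frac{\kappa}{\sqrt t}\int_{|y|<1}\frac{|u(x)-u(x-y)|}{|y|^N}\,dy\leq C\frac{\kappa^2}t\big(1+\log(1/t)\big).$$
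By (\ref{loglog}), this too is integrable on $(0,T)$.

For $s>0$, the function $\kappa/t$ is bounded on $[s,T]$, so Proposition \ref{flow} applies on that interval. Integrating along the flow, and using that $\log\rho$ is bounded, we get $\|\Theta(s)\|_\infty\leq\|\Theta(T)\|_\infty+C$ uniformly in $s$. But as $s\to0$,
$$\Theta(s)\longrightarrow K_1*m_0=\alpha(\psi-\eta*\psi)\qquad\text{in }\mathcal D',$$
and this function is not essentially bounded. This contradiction proves the theorem.\hfill$\Box$

\section{Appendix}

We prove here the two estimates on nearby flows that were used in Section \ref{uniq}.

\begin{lemma}\label{comp}
Let $|\Psi(x)-x|\leq d\leq r$, and suppose that $\int\xi\circ\Psi\leq C\int\xi$ for all $\xi\geq0$. Then
$$\|E_r(\phi\circ\Psi-\phi)\|_2\leq Cd\,\|E_r\n\phi\|_2.$$
\end{lemma}

\begin{proof}
Let $\phi_d(x)$ be the mean of $\phi$ on $B(x,d)$. Minkowski's inequality gives $\|E_r(\phi-\phi_d)\|_2\leq Cd\|E_r\n\phi\|_2$. By the assumptions on $\Psi$, the same bound holds for $(\phi-\phi_d)\circ\Psi$. Finally,
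$$|\phi_d(\Psi(x))-\phi_d(x)|\leq d\sup_{B(x,d)}|\n\phi_d|\leq Cd^{1-N}\int_{B(x,2d)}|\n\phi|,$$
and Minkowski's inequality applies once more.
\end{proof}

The map $\Psi=X_1\circ X_2^{-1}$ satisfies the second hypothesis, because the Jacobians $\rho_0/\sigma_i$ lie between $M^{-2}$ and $M^2$.

\begin{lemma}\label{ker}
In the setting of Section \ref{uniq}, the operators (\ref{KK}) satisfy, for $|\beta|\leq1$,
\begin{align*}
|\cK_i[\beta]|&\leq C\sqrt t,&|(\cK_1-\cK_2)[\beta]|&\leq C\sqrt t\,LY,\\
|\dot\cK_i[\beta]|&\leq Ct^{-1/2},&|(\dot\cK_1-\dot\cK_2)[\beta]|&\leq Ct^{-1/2}L(LY+V).
\end{align*}
\end{lemma}

\begin{proof}
Fix $t$ and $y$. Put $d=\sqrt t\,Y(t)$, $\varrho_i=|X_i(y)-X_i(y')|$ and $l(\varrho)=\log(e+\sqrt t/\varrho)$. Note that $l(d)\leq CL$. Since $X_{i\#}\rho_0\leq M$, for any $\xi\geq0$ we have
$$\int\xi(\varrho_i)\rho_0(y')\,dy'\leq C\int_0^\infty\xi(\varrho)\varrho^{N-1}d\varrho.$$
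By (\ref{VR}) and $\kappa\leq C$, we also have $|U_i(y)-U_i(y')|\leq Ct^{-1}\varrho_i\,l(\varrho_i)$. Together with (\ref{K}), this proves the two bounds on the left.

The vectors $X_i(y)-X_i(y')$, $i=1,2$, differ by at most $2d$. The kernel $\p_tK_t$ is smooth, with $|\n\p_tK_t|\leq Ct^{-1-N/2}$. It therefore contributes at most $Cd/t$ to $\dot\cK_1-\dot\cK_2$. For the singular kernels we split the integral in two.

Where $\varrho_1\leq4d$, we have $\varrho_2\leq6d$, and we estimate the two flows separately. The contributions to $\cK_1-\cK_2$ and to $\dot\cK_1-\dot\cK_2$ are at most $Cd$ and $Ct^{-1}\int_0^{6d}l\,d\varrho\leq CdL/t$ respectively.

Where $\varrho_1>4d$, the integrands vanish unless $\varrho_1\leq2\sqrt t$. The segment joining the two vectors stays at distance at least $\varrho_1/2$ from the origin. By the mean value theorem and (\ref{K}), the differences of the integrands are bounded respectively by
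$$Cd\,\varrho_1^{-N}\qquad\text{and}\qquad C\Big(\frac V{\sqrt t}+\frac dt\,l(\varrho_1)\Big)\varrho_1^{-N}.$$
In this region $l(\varrho_1)\leq CL$, and $\int_{4d}^{2\sqrt t}d\varrho/\varrho\leq L$. The two bounds on the right follow.
\end{proof}

\end{document}
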